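\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{fac}{Fact}
\newtheorem{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\na}{\mathbb N}
\newcommand{\z}{\mathbb Z}
\newcommand{\p}{\mathscr P}
\newcommand{\Q}{\mathscr Q}
\newcommand{\G}{\mathscr G}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{\mathbf h_{\mathsf{top}}}
\newcommand{\dist}{\mathsf{dist}}

\title[A horseshoe in the mean]{Positive topological entropy implies a horseshoe in the mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Misiurewicz's horseshoe formula for the topological entropy holds for every continuous map of a compact metric space, provided that orbits are compared by their mean distance. In the same sense, every system contains all expansive and all $C^\infty$ systems of smaller entropy.
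\end{abstract}

\maketitle

\section{Introduction}

On the interval, the chaos caused by positive entropy has a complete explanation. By a theorem of Misiurewicz \cite{M2}, the topological entropy of a continuous interval map $T$ is the supremum of the numbers $\frac1p\log k$ such that $T^p$ has a horseshoe with $k$ branches. Katok \cite{K} found horseshoes in $C^{1+\alpha}$ surface diffeomorphisms of positive entropy. For general topological dynamical systems (continuous self-maps of compact metric spaces) such statements are false. A system of positive entropy can be strictly ergodic \cite{HK}. From dimension three on, even a $C^\infty$ diffeomorphism of positive entropy may have only two values of entropy among its ergodic measures \cite{LT}, so that none of its powers contains a copy of a full shift.

Nevertheless, some consequences of a horseshoe have been proved in full generality, one at a time. Positive entropy implies Li--Yorke chaos \cite{BGKM}. Downarowicz \cite{D1} showed that it implies the distributional chaos DC2, as conjectured by Sm\'ital; see \cite{DL,HLY} for refinements. At the end of \cite{D1} he observed that the orbits in his scrambled set all approach one another at the same times, and asked whether positive entropy forces a less synchronized behavior.

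The closest general substitute for the horseshoe itself is combinatorial independence \cite{GW,HY,KL}, also called a weak horseshoe \cite{HL}: along some set of times of positive density, the visits to $k$ disjoint closed sets can be prescribed freely. This gives no control of the orbits at the remaining times, so similar itineraries need not produce similar orbits. Nor does it give the analog of Misiurewicz's formula. Burguet and Shi noticed that in a uniquely ergodic system the density times $\log k$ never exceeds $\frac13\log3$ (see \cite[Section 3.1]{GL}).

We show that the whole horseshoe is present in every system, with the correct entropy, when orbits are compared as they are in the definition of DC2.

\begin{theorem}\label{main}
For every topological dynamical system $(X,T)$,
$$
\htop(T)=\sup\Bigl\{\frac{\log k}{p}:\ T^p\text{ has a $k$-horseshoe in the mean}\Bigr\}.
$$
Moreover, if $\mu$ is an ergodic measure and $\frac1p\log k<h_\mu(T)$, then every Borel set of positive measure $\mu$ contains such a horseshoe.
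\end{theorem}

Here is the meaning of the terms. We assume that all metrics are bounded by $1$ and we write
$$
D_n(x,x')=D_n^T(x,x')=\frac1n\sum_{i=0}^{n-1}\dist(T^ix,T^ix').
$$
As pointed out in \cite{D1}, a pair is DC2-scrambled exactly when $\liminf D_n(x,x')=0$ and $\limsup D_n(x,x')>0$.

\begin{definition}\label{def}
Let $(Y,S)$ and $(X,T)$ be topological dynamical systems. A map $\varphi$ from $Y$, or from a subset of $Y$, to $X$ is a \emph{mean embedding} if for every $\eps>0$ there are $\delta>0$ and $N$ such that, for all $n\ge N$ and all $y,y'$ in the domain,
\begin{align*}
D_n^S(y,y')<\delta\ &\Longrightarrow\ D_n^T(\varphi y,\varphi y')<\eps,\\
D_n^T(\varphi y,\varphi y')<\delta\ &\Longrightarrow\ D_n^S(y,y')<\eps.
\end{align*}
A \emph{$k$-horseshoe in the mean} is the image of a continuous mean embedding of the one-sided full shift on $k$ symbols.
\end{definition}

Thus \emph{every} symbolic sequence is represented by an orbit, and at \emph{every} large time two orbits are close on average if and only if the two sequences are. A mean embedding is not required to commute with the dynamics; by the examples above, this cannot be required. It can identify two points only if their mean distance tends to zero.

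The full shift can be replaced by any \emph{asymptotically $h$-expansive} system in the sense of \cite{M1} (the definition is recalled in Section \ref{smaller}). This class contains all systems of entropy zero, all expansive systems, and all $C^\infty$ maps of compact manifolds \cite{Bz}. Within it, apart from the case of equal entropies, the entropy decides which system embeds in which.

\begin{theorem}\label{embed}
If $(Y,S)$ is asymptotically $h$-expansive and $(X,T)$ is any system with $\htop(S)<\htop(T)$, then there is a mean embedding of $Y$ in $X$. Conversely, a mean embedding of any system $(Y,S)$ in $(X,T)$ implies $\htop(S)\le\htop(T)$.
\end{theorem}

On the interval, distributional chaos is equivalent to positive entropy \cite{SS}, while in general it is strictly weaker. Mean embeddings restore an equivalence.

\begin{corollary}\label{equiv}
The following conditions are equivalent:
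\begin{enumerate}[\rm(a)]
\item $\htop(T)>0$;
\item some power of $T$ has a $2$-horseshoe in the mean;
\item every system of entropy zero has a mean embedding in $(X,T)$.
\end{enumerate}
\end{corollary}

A scrambled set with a desired pattern of approaches and separations can now be written down in the full shift and transported to $X$. The next statement is an example. It contains the theorem of \cite{D1} and answers the question asked there.

\begin{corollary}\label{asyn}
If $\htop(T)>0$, then there are a Cantor set $C\subset X$ and $\delta>0$ with the following property. For every finite partition of $C$ into relatively clopen sets there is a sequence $n_l\to\infty$ such that $D_{n_l}(x,x')\to0$ uniformly over the pairs lying in a common piece, while $D_{n_l}(x,x')\ge\delta$ for all other pairs in $C$.
\end{corollary}

Let us indicate where the difficulty lies. Austin's weak Pinsker theorem \cite{A} splits off a Bernoulli shift of almost full entropy, and measure-theoretic isomorphisms respect the mean closeness of typical orbits \cite{OW,DL}. These known facts represent in $X$ a set $K$ of sequences of positive measure, about which we know nothing else. The new step is to embed the entire full shift of slightly smaller entropy in an arbitrary such set. Coding all sequences into a closed set of positive measure is the subject of the Ku\v cera--G\'acs theorem \cite{Ku,G1}, but that coding does not respect the Hamming distance. Codes with a bounded window do respect it, but they cannot work (see Remark \ref{local}). We will mask each sequence by a pad that behaves as if it were random for this particular sequence, yet changes little when the sequence changes little. All the pads are found simultaneously, by Brouwer's fixed point theorem.

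Throughout, $\na=\{0,1,\dots\}$, logarithms are natural, and $\sigma$ is the shift. By $d$ we denote the normalized Hamming distance between words of equal length, and by $d_n$ this distance applied to the first $n$ symbols of two sequences. The letter $\lambda$ stands for the uniform product measure on words or sequences. For standard facts on entropy we refer to \cite{D2}.

\section{Some tools}

\subsection{Mean embeddings}

Definition \ref{def} says that for all sequences of points $y_l,y_l'$ and of times $n_l\to\infty$,
\begin{equation}\label{seq}
D^S_{n_l}(y_l,y'_l)\to0\iff D^T_{n_l}(\varphi y_l,\varphi y'_l)\to0.
\end{equation}
The left side means that, for each $t>0$, the proportion of times $i<n_l$ with $\dist(S^iy_l,S^iy'_l)\ge t$ tends to zero. Together with uniform continuity, this gives the following.

\begin{fac}\label{basic}
A composition of mean embeddings is a mean embedding. For $L\ge1$, a map is a mean embedding with respect to $S,T$ if and only if it is one with respect to $S^L,T^L$. In a shift space, $D_n$ may be replaced by $d_n$. It suffices to check \eqref{seq} for times taken from a fixed increasing sequence of integers in which the ratios of consecutive terms tend to $1$.
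\end{fac}

The next lemma reflects the known fact that entropy can be computed with the mean metrics (see e.g.\ \cite{GJ}).

\begin{lemma}\label{mono}
If $(Y,S)$ has a mean embedding in $(X,T)$, then $\htop(S)\le\htop(T)$.
\end{lemma}

\begin{proof}
Let $0\le h<h'<\htop(S)$. Choose an ergodic measure $\nu$ and a finite partition $\p$ with boundary of measure zero such that $h_\nu(S,\p)>h'$. Let $\gamma>0$ be so small that Hamming balls of radius $2\gamma$ contain at most $e^{(h'-h)n}$ $\p$-names of length $n$. Take an open neighborhood $U$ of the boundary with $\nu(U)<\gamma$. There is $t>0$ such that each point outside $U$ is at distance at least $t$ from the atoms not containing it.

Let $Y_n$ consist of the points that visit $U$ at most $\gamma n$ times before time $n$ and whose $n$-cylinder has measure at most $e^{-h'n}$. By the Ergodic and Shannon--McMillan Theorems, $\nu(Y_n)\ge\frac12$ for large $n$. If $y\in Y_n$ and $D_n(y,y')<\gamma t$, then the names of $y$ and $y'$ differ in at most $2\gamma n$ places. So the points $y'\in Y_n$ with this property have joint measure at most $e^{-hn}$. Hence $Y_n$ contains at least $\frac12e^{hn}$ points at mutual $D_n$-distances at least $\gamma t$. For large $n$ their images are $(n,\delta)$-separated, with $\delta$ independent of $n$. Thus $\htop(T)\ge h$.
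\end{proof}

\subsection{Simultaneous selection}

The following lemma is the key to the paper. In the application, $f_y$ will be the indicator of a small set which $u_y$ has to avoid, and $W(y,z)$ will measure how much we want $u_y$ and $u_z$ to be close. It is essential that the size of the index set does not appear.

\begin{lemma}\label{select}
Let $V$ be a finite set and let $\ell\ge1$, $\tau>0$. Suppose that bounded Borel functions $f_y:[0,1)^\ell\to[0,\infty)$ and numbers $W(y,z)\ge0$ satisfy
$$
\int f_y(u)\,du+\sum_{z\in V}W(y,z)<\tau\qquad\text{for all }y\in V.
$$
Then there are points $u_y\in[0,1)^\ell$ and numbers $s_y>0$ such that
$$
f_y(u_y)+\sum_{z\in V}W(y,z)\,\frac{s_z}{s_y}\,e^{\|u_y-u_z\|^2/2}<\tau\qquad\text{for all }y\in V,
$$
where $\|\cdot\|$ is the Euclidean norm.
\end{lemma}

The proof borrows two ideas from the theory of algorithmic randomness: Levin's fixed point construction of a neutral measure (\cite{Le}, see also \cite{G2}) and Vovk's comparison of two measures by means of the Hellinger affinity \cite{V}.

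\begin{proof}
We may assume that $\tau=1$. First let $\ell=1$. Denote the left side of the hypothesis by $m_y$ and fix $\theta$ with $\max m_y<\theta<1$. Put $\gamma=1-\max m_y/\theta>0$ and choose an integer $R$ with $\theta e^{|V|/R}<1$. Let $\Delta$ be the compact convex set of probability vectors on $\{1,\dots,R\}$ with all entries at least $\gamma/R$.

Given $q=(q_y)_{y\in V}\in\Delta^V$, cut $[0,1)$, for each $y$, into consecutive intervals $J_y(1),\dots,J_y(R)$ of lengths $q_y(1),\dots,q_y(R)$. Define
$$
a(y,z)=\sum_{r=1}^R\sqrt{q_y(r)q_z(r)},\qquad
B_y(r)=\int_{J_y(r)}f_y+\sum_{z\in V}W(y,z)\frac{\sqrt{q_y(r)q_z(r)}}{a(y,z)}.
$$
These quantities are continuous in $q$, and $\sum_rB_y(r)=m_y$. Therefore
$$
q_y(r)\longmapsto\frac{B_y(r)}{\theta}+\frac{1-m_y/\theta}{R}
$$
is a continuous self-map of $\Delta^V$. From now on $q$ is a fixed point, which exists by Brouwer's theorem. Then $B_y(r)\le\theta q_y(r)$ for all $y$ and $r$.

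Fix one $r$ with $\sum_yq_y(r)\le|V|/R$. Let $s_y=\sqrt{q_y(r)}$ and pick $u_y\in J_y(r)$ at which $f_y$ does not exceed its average over $J_y(r)$. Dividing by $q_y(r)$ we get
\begin{equation}\label{fixed}
f_y(u_y)+\sum_{z\in V}W(y,z)\,\frac{s_z}{s_y}\,\frac1{a(y,z)}\le\theta.
\end{equation}
The left endpoints of $J_y(r)$ and $J_z(r)$ differ by at most $v=\frac12\|q_y-q_z\|_1$, so $|u_y-u_z|\le v+|V|/R$. Since both $|u_y-u_z|$ and $v$ are at most $1$, this gives $(u_y-u_z)^2\le v^2+2|V|/R$. Write $a=a(y,z)$. By the Cauchy--Schwarz inequality,
$$
v^2\le\tfrac14\,\|\sqrt{q_y}-\sqrt{q_z}\|^2\,\|\sqrt{q_y}+\sqrt{q_z}\|^2=1-a^2\le-2\log a.
$$
Hence $e^{(u_y-u_z)^2/2}\le e^{|V|/R}/a$, and the assertion follows from \eqref{fixed} and the choice of $R$.

For $\ell>1$ we use induction. The case just proved, applied to the functions $t\mapsto\int f_y(t,u)\,du$, yields first coordinates $t_y$ and numbers $s'_y$. Its conclusion is the hypothesis of the lemma in dimension $\ell-1$ for the functions $f_y(t_y,\cdot)$ and the weights $W(y,z)(s'_z/s'_y)e^{(t_y-t_z)^2/2}$. This yields the remaining coordinates and numbers $s''_y$. We put $s_y=s'_ys''_y$.
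\end{proof}

\subsection{Permuted pads}

Fix integers $k\ge2$, $c\ge1$ and the groups
$$
F=\z/k\z,\qquad\Sigma=F^c,\qquad A=F^{c+1}.
$$
Let $\pi=(\pi_1,\dots,\pi_c)$ be permutations of $\{1,\dots,\ell\}$. For a word $y\in\Sigma^\ell$ and a \emph{pad} $b\in F^\ell$ we define $\Phi_\pi(y,b)\in A^\ell$ by
$$
\Phi_\pi(y,b)_i=\bigl(b_i,\ y_i^1+b_{\pi_1(i)},\ \dots,\ y_i^c+b_{\pi_c(i)}\bigr).
$$
The symbol $y_i$ can be read from the positions $i,\pi_1(i),\dots,\pi_c(i)$ of this word. So, for $w=\Phi_\pi(y,b)$ and $w'=\Phi_\pi(y',b')$,
\begin{equation}\label{lip}
d(y,y')\le(c+1)\,d(w,w'),\qquad d(w,w')\le d(y,y')+(c+1)\,d(b,b').
\end{equation}

With suitable permutations, most pads bring every word $y$ close to each of many prescribed sets.

\begin{lemma}\label{perm}
For each integer $M\ge1$ there is $\ell(M)$ with the following property. Let $\ell\ge\ell(M)$ and let $\G$ be a family of at most $|A|^{M\ell}$ sets $G\subset A^\ell$, each with $\lambda(G)\ge\ell^{-4}$. Then there is $\pi$ such that for all $y\in\Sigma^\ell$ and $G\in\G$,
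$$
\lambda\bigl\{b\in F^\ell:\ d(\Phi_\pi(y,b),G)>\tfrac1M\bigr\}\le\ell^{-4}.
$$
\end{lemma}

\begin{proof}
Put $\eps=\frac1M$ and $N_G=\{w:d(w,G)>\eps\}$. Let $m$ be the mean of $d(\cdot,G)$. By the bounded differences inequality \cite{Mc}, a deviation of this function from $m$ by $x$ or more, in a given direction, has probability at most $e^{-2\ell x^2}$. In particular $\ell^{-4}\le\lambda(G)\le e^{-2\ell m^2}$, so $m$ is uniformly small for large $\ell$, and then
$$
\lambda(N_G)\le e^{-2\ell(\eps-m)^2}\le e^{-\eps^2\ell}.
$$

Put $\gamma=(M+1)\log|A|+1$ and fix an integer $t$ with $t\eps^2\ge(c+1)\gamma$. Choose $\pi_1,\dots,\pi_c$ independently and uniformly at random. Fix $y$ and $G$ and let $P(\pi)$ be the measure appearing in the statement. Then $\mathbb E\,P(\pi)^t$ is the probability that $\Phi_\pi(y,b^r)\in N_G$ for $r=1,\dots,t$, where $b^1,\dots,b^t$ are independent uniform pads, independent of $\pi$.

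Regard $\mathbf b=(b^1,\dots,b^t)$ as a word of length $\ell$ over $F^t$, and call the set of its rearrangements its \emph{class}. There are at most $(\ell+1)^{k^t}$ classes. Call a class \emph{small} if it has fewer than $e^{-\gamma\ell}k^{t\ell}$ elements. The class of $\mathbf b$ is small with probability at most $(\ell+1)^{k^t}e^{-\gamma\ell}$. Given $\mathbf b$, the words $\mathbf b\circ\pi_1,\dots,\mathbf b\circ\pi_c$ are independent and uniform in its class. The tuple $(\Phi_\pi(y,b^r))_{r\le t}$ determines $\mathbf b$ and these $c$ words. So the probability that the class is not small and the tuple takes a given value is at most
$$
k^{-t\ell}\bigl(e^{\gamma\ell}k^{-t\ell}\bigr)^c=e^{c\gamma\ell}|A|^{-t\ell}.
$$
Summing over $N_G^t$ we obtain
$$
\mathbb E\,P(\pi)^t\le(\ell+1)^{k^t}e^{-\gamma\ell}+e^{c\gamma\ell-t\eps^2\ell}\le2(\ell+1)^{k^t}e^{-\gamma\ell}.
$$
There are at most $e^{(\gamma-1)\ell}$ pairs $(y,G)$. By Markov's inequality, the probability that $P(\pi)>\ell^{-4}$ for at least one of them is at most $2\ell^{4t}(\ell+1)^{k^t}e^{-\ell}$. This is less than $1$ for large $\ell$.
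\end{proof}

\section{The main proof}

Theorem \ref{main} will be reduced to the following statement about sequences, in which $\Sigma=F^c$ and $A=F^{c+1}$ are as above.

\begin{proposition}\label{cube}
For every compact set $K\subset A^\na$ with $\lambda(K)>0$ there is a continuous mean embedding of the full shift $\Sigma^\na$ in $A^\na$ whose image lies in $K$.
\end{proposition}

\subsection{Reduction to a set of positive measure}\label{reduction}

Lemma \ref{mono}, applied to $T^p$, shows that the supremum in Theorem \ref{main} is at most $\htop(T)$. By the variational principle, it remains to prove the second assertion. The case $k=1$ is trivial. So let $\mu$ be ergodic, $k\ge2$, $\frac1p\log k<h_\mu(T)$ and $\mu(E)>0$.

We use two results. Austin's theorem \cite{A} says that, for every $\eps>0$, an ergodic automorphism of a standard probability space is isomorphic to the product of a Bernoulli shift and an automorphism of entropy less than $\eps$. Ornstein's theorem \cite{O} says that Bernoulli shifts of the same entropy, finite or infinite, are isomorphic.

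By the former, the natural extension of $(X,\mu,T)$ has a direct Bernoulli factor of some entropy $h>\frac1p\log k$. Choose $c$ with $(c+1)\log k<pch$ and put $L=pc$. By the latter, the $L$th power of this factor is the product of $(A^\z,\lambda,\sigma)$ and another Bernoulli shift. So the $L$th power of the natural extension can be written as
$$
(A^\z\times Z,\ \lambda\times\nu,\ U),\qquad U=\sigma\times R,
$$
where $(Z,\nu,R)$ is an automorphism, not necessarily ergodic. Let $\psi:A^\z\times Z\to X$ be the factor map. It carries $\lambda\times\nu$ to $\mu$, it satisfies $\psi\circ U=T^L\circ\psi$ almost everywhere, and the sigma-algebras generated by $\psi\circ U^{-r}$ increase, as $r\to\infty$, to the whole sigma-algebra.

Fix an injection $\iota:A\to[0,1]$. For every $m$ there are an integer $r_m$, a measurable map $g_m:A^\z\times Z\to X$ depending only on $z$ and $w_{-r_m},\dots,w_{r_m}$, and a continuous function $e_m:X\to[0,1]$, such that
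$$
\xi_m(w,z)=\dist\bigl(\psi(w,z),g_m(w,z)\bigr)+\bigl|\iota(w_{r_m})-e_m(\psi(w,z))\bigr|
$$
has integral less than $4^{-m}$. For the first summand this follows by approximating $\psi$ with simple functions. For the second, if $r$ is large enough, then $\iota(w_0)$ is close in $L^1$ to $e\circ\psi\circ U^{-r}$ for some continuous $e$, and we compose with $U^r$.

By the maximal ergodic inequality, the set where some ergodic average of $\xi_m$ exceeds $2^{-m}$ has measure at most $2^{-m}$. So, for large $m_0$, there is a subset of $\psi^{-1}(E)$ of positive measure on which $\psi\circ U^i=T^{Li}\circ\psi$ for all $i\ge0$ and
\begin{equation}\label{averages}
\frac1n\sum_{i<n}\xi_m\circ U^i\le2^{-m}\qquad\text{for all }n\ge1,\ m\ge m_0.
\end{equation}
By Fubini's theorem we can fix $z$ and the negative coordinates of $w$ so that the corresponding section of this subset has positive measure in $A^\na$. By Lusin's theorem the section contains a compact set $K$ of positive measure on which the map $\Psi:K\to E$ induced by $\psi$ is continuous.

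Let $w,w'\in K$, $x=\Psi w$ and $x'=\Psi w'$. From \eqref{averages} we get, for all $m\ge m_0$,
\begin{gather*}
D_n^{T^L}(x,x')\le2^{1-m}+(2r_m+1)\,d_n(w,w')+\frac{r_m}n,\\
\frac1n\sum_{i<n}|\iota(w_{i+r_m})-\iota(w'_{i+r_m})|\le2^{1-m}+\frac1n\sum_{i<n}|e_m(T^{Li}x)-e_m(T^{Li}x')|.
\end{gather*}
Since $m$ is arbitrarily large and each $e_m$ is uniformly continuous, these inequalities give the two implications in \eqref{seq}. So $\Psi$ is a mean embedding of $K$ in $(X,T^L)$.

Compose $\Psi$ with the map from Proposition \ref{cube} and identify $(\Sigma^\na,\sigma)$ with $(F^\na,\sigma^c)$. We get a continuous mean embedding of $(F^\na,\sigma^c)$ in $(X,T^{pc})$ with values in $E$. By Fact \ref{basic} it is also a mean embedding of $(F^\na,\sigma)$ in $(X,T^p)$. Thus Theorem \ref{main} follows from Proposition \ref{cube}, which we prove in the next two subsections.

\subsection{Construction of the embedding}

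We begin by cutting the time into blocks. Start from a large integer $n_0$. Given $n_j$, let $M_j$ be the largest integer $M$ with $M\le\sqrt{n_j}$ and $\ell(M)\le\sqrt{n_j}$, where $\ell(M)$ comes from Lemma \ref{perm}. Put
$$
\ell_j=\lceil n_j/M_j\rceil,\qquad n_{j+1}=n_j+\ell_j.
$$
Then $M_j\to\infty$, $n_{j+1}/n_j\to1$ and $\ell_j\ge\sqrt{n_j}\ge\ell(M_j)$. Since $\sum_j\ell_j^{-4}\le\sum_{n\ge n_0}n^{-2}$, we can take $n_0$ so large that
\begin{equation}\label{sum}
\sum_{j\ge0}\ell_j^{-4}<\min\{\lambda(K),\tfrac14\}.
\end{equation}

Call a vector in $[0,1)^\ell$ \emph{well spread} if each interval $J\subset[0,1)$ contains at most $\ell(|J|+\ell^{-1/4})$ of its coordinates. By the Dvoretzky--Kiefer--Wolfowitz inequality, the other vectors have joint measure at most $2e^{-\sqrt\ell/2}$. Enlarging $n_0$, we assume that this is at most $\ell^{-4}$ for all $\ell\ge\sqrt{n_0}$. To a vector $v$ we associate the pad $\lfloor kv\rfloor$, taken coordinatewise. If $v$ is uniformly distributed, so is its pad.

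For a word $w$ let $\lambda(K|w)$ be the conditional measure of $K$ in the cylinder of $w$. For $w\in A^{n_j}$ put
$$
G(w)=\{g\in A^{\ell_j}:\ \lambda(K|wg)\ge\lambda(K|w)-\ell_j^{-4}\}.
$$
The numbers $\lambda(K|wg)$ lie in $[0,1]$ and have mean $\lambda(K|w)$, hence $\lambda(G(w))\ge\ell_j^{-4}$. There are at most $|A|^{n_j}\le|A|^{M_j\ell_j}$ such sets. We apply Lemma \ref{perm} to this family and denote the resulting map $\Phi_\pi$ by $\Phi_j$.

Finally, for a word $z\in\Sigma^n$ with exactly $m$ nonzero symbols let
$$
\kappa(z)=\int_0^1\Bigl(\frac t{|\Sigma|-1}\Bigr)^m(1-t)^{n-m}\,dt=\frac1{(n+1)\binom nm(|\Sigma|-1)^m}.
$$
These are the values on cylinders of a mixture of product measures on $\Sigma^\na$. We have $\kappa(-z)=\kappa(z)$ and, for $y,y'\in\Sigma^n$,
\begin{equation}\label{kappa}
-\log\kappa(y'-y)\le\log(n+1)+n\,\beta(d(y,y')),
\end{equation}
where $\beta(t)=-t\log t-(1-t)\log(1-t)+t\log|\Sigma|$ tends to $0$ with $t$.

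\medskip
By induction on $j$ we now assign to every $y\in\Sigma^{n_j}$ a word $w(y)\in A^{n_j}$, a vector $u(y)\in[0,1)^{n_j}$ and a number $s(y)>0$. Writing
$$
W_j(y,y')=\frac{\kappa(y'-y)}4\cdot\frac{s(y')}{s(y)}\cdot e^{\|u(y)-u(y')\|^2/2},\qquad
\tau_j=\frac12+2\sum_{i<j}\ell_i^{-4},
$$
we require that for all $y\in\Sigma^{n_j}$,
\begin{gather}
\lambda(K|w(y))\ge\lambda(K)-\sum_{i<j}\ell_i^{-4},\label{inv1}\\
\sum_{y'\in\Sigma^{n_j}}W_j(y,y')<\tau_j.\label{inv2}
\end{gather}
Note that $\tau_j<1$, by \eqref{sum}. For $j=0$ we take $u(y)=0$, $s(y)=1$, and we let $w(y)$ be one fixed word $w$ with $\lambda(K|w)\ge\lambda(K)$.

Suppose that stage $j$ is complete. Write each $y\in\Sigma^{n_{j+1}}$ as $y^-y^+$, where $y^-$ has length $n_j$. Call $v\in[0,1)^{\ell_j}$ \emph{bad for $y$} if it is not well spread or if
$$
d\bigl(\Phi_j(y^+,\lfloor kv\rfloor),\,G(w(y^-))\bigr)>1/M_j.
$$
Let $f_y$ be the indicator of the set of vectors bad for $y$. Then $\int f_y\le2\ell_j^{-4}$. Put
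$$
W(y,z)=W_j(y^-,z^-)\,\frac{\kappa(z-y)}{\kappa(z^--y^-)}\qquad(y,z\in\Sigma^{n_{j+1}}).
$$
The fraction sums to $1$ over $z^+$, so $\sum_zW(y,z)<\tau_j$. Thus Lemma \ref{select} applies with $V=\Sigma^{n_{j+1}}$ and $\tau=\tau_{j+1}$. It gives vectors $u_y\in[0,1)^{\ell_j}$ and numbers $s_y$. We let $u(y)$ be the concatenation of $u(y^-)$ and $u_y$, and we put $s(y)=s(y^-)s_y$. The conclusion of the lemma then reads
$$
f_y(u_y)+\sum_zW_{j+1}(y,z)<\tau_{j+1}<1.
$$
This gives \eqref{inv2} at stage $j+1$. It also shows that $f_y(u_y)=0$, that is, $u_y$ is not bad for $y$. So we can pick $g\in G(w(y^-))$ with
\begin{equation}\label{correction}
d\bigl(g,\Phi_j(y^+,\lfloor ku_y\rfloor)\bigr)\le1/M_j
\end{equation}
and put $w(y)=w(y^-)g$. The definition of $G(w(y^-))$ gives \eqref{inv1}, and the induction is complete.

For an infinite sequence $y\in\Sigma^\na$, the words and vectors assigned to its prefixes extend one another. They define $w(y)\in A^\na$ and $u(y)\in[0,1)^\na$. The map $y\mapsto w(y)$ is continuous, because each coordinate depends on finitely many symbols of $y$. By \eqref{sum} and \eqref{inv1}, every cylinder containing $w(y)$ meets $K$. Since $K$ is closed, $w(y)\in K$.

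\subsection{Verification of the two implications}

By Fact \ref{basic} it is enough to consider the times $n=n_j$. Below, $o(1)$ denotes a quantity tending to zero as $j\to\infty$, uniformly in $y,y'\in\Sigma^\na$. Put $b(y)=\lfloor ku(y)\rfloor$.

We sum \eqref{lip} over the blocks. The initial segment of length $n_0$ and the corrections \eqref{correction} affect a proportion $o(1)$ of the positions, since $M_j\to\infty$. Hence
\begin{gather}
d_n(y,y')\le(c+1)\,d_n(w(y),w(y'))+o(1),\label{back}\\
d_n(w(y),w(y'))\le d_n(y,y')+(c+1)\,d_n(b(y),b(y'))+o(1).\label{forth}
\end{gather}
Inequality \eqref{back} gives one of the implications. For the other we have to compare the pads.

By \eqref{inv2}, the two values of $W_j$ at the prefixes of $y$ and $y'$, taken in either order, are smaller than $1$. In their product the numbers $s$ cancel. Taking logarithms and using \eqref{kappa}, we obtain
\begin{equation}\label{pads}
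\frac1n\sum_{i<n}\bigl(u_i(y)-u_i(y')\bigr)^2\le2\beta(d_n(y,y'))+\frac{2\log(4(n+1))}n.
\end{equation}
Fix $\eta>0$. If $b_i(y)\ne b_i(y')$, then either $|u_i(y)-u_i(y')|>\eta$, or $u_i(y)$ lies within $\eta$ of one of the points $\frac1k,\dots,\frac{k-1}k$. The frequency of the first case is controlled by \eqref{pads}. The frequency of the second is at most $2k\eta+o(1)$, because all blocks of $u(y)$ after the initial segment are well spread. Thus
$$
d_n(b(y),b(y'))\le2\eta^{-2}\beta(d_n(y,y'))+2k\eta+o(1).
$$
Since $\eta$ is arbitrary, $d_n(y,y')\to0$ forces $d_n(b(y),b(y'))\to0$, and then, by \eqref{forth}, $d_n(w(y),w(y'))\to0$. This proves Proposition \ref{cube} and Theorem \ref{main}. \qed

\subsection{Systems of smaller entropy}\label{smaller}

We turn to Theorem \ref{embed}. Its second assertion is Lemma \ref{mono}. Let $\rho_L(y,y')=\max_{i<L}\dist(S^iy,S^iy')$. Recall that $(Y,S)$ is asymptotically $h$-expansive if for every $\theta>0$ there is $\eps>0$ with the following property: for every $\eps'>0$ and all large $L$, each set of $\rho_L$-diameter at most $\eps$ can be covered by at most $e^{\theta L}$ $\rho_L$-balls of radius $\eps'$.

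Put $h=\htop(S)$ and fix $\theta>0$ with $h+3\theta<\htop(T)$. We will find $k$ and $p$ with $\frac1p\log k\le h+3\theta$ and a mean embedding $\chi$ of $(Y,S^p)$ in the full $k$-shift. By Theorem \ref{main} and Fact \ref{basic} this is sufficient. The construction is a nonequivariant, and hence simpler, relative of the small boundary and embedding arguments of \cite{Li,Bg}.

Choose $\eps_j\searrow0$ ($j\ge0$) so that, for $j\ge1$, the number $4\eps_{j-1}$ can serve as $\eps$ for $\theta2^{-j}$. Take $L_0=p$ so large that $Y$ has an $\eps_0$-net $Z_0$ for $\rho_p$ with $|Z_0|\le e^{(h+\theta)p}$, and that $k_1=\lceil e^{\theta p}\rceil\le e^{2\theta p}$. For $j\ge1$ choose a large common multiple $L_j$ of $L_{j-1}$ and $2^jp$, and a finite $\frac{\eps_j}2$-net $Z_j$ for $\rho_{L_j}$. By the definition with $\eps'=\frac{\eps_j}2$, we can arrange that
\begin{itemize}
\item each set of $\rho_{L_j}$-diameter at most $4\eps_{j-1}$ is covered by at most $e^{\theta2^{-j}L_j}$ closed $\rho_{L_j}$-balls of radius $\eps_j$ with centers in $Z_j$.
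\end{itemize}
We call $I=[aL_j,(a+1)L_j)$, where $a\in\na$, an interval \emph{of level $j$}, and we write $\rho_I(y,z)=\rho_{L_j}(S^{aL_j}y,z)$.

To each interval $I$ of level $j$ attach a threshold $t_I\in[\eps_j,2\eps_j]$, independently and uniformly at random. Say that $I$ is \emph{$\eta$-critical for $y$} if $|\rho_I(y,z)-t_I|\le\eta$ for some $z\in Z_j$. We claim that almost surely
\begin{itemize}
\item[$(*)$] for all $j$ and $\gamma>0$ there is $\eta>0$ such that, for large $m$ and all $y\in Y$, at most $\gamma m$ of the first $m$ intervals of level $j$ are $\eta$-critical for $y$.
\end{itemize}
Indeed, for fixed $\eta$ and large $m$ there is an $\eta$-net for $\rho_{mL_j}$ with at most $e^{(h+1)mL_j}$ points. If some $y$ has more than $\gamma m$ $\eta$-critical intervals, then some point of the net has more than $\gamma m$ $2\eta$-critical ones. For small $\eta$ the probability of this is at most
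$$
e^{(h+1)mL_j}\,2^m\,\bigl(4\eta|Z_j|/\eps_j\bigr)^{\gamma m},
$$
which is summable in $m$ once $\eta$ is small enough. The Borel--Cantelli Lemma, applied for all $j$ and rational $\gamma$, proves the claim. We fix thresholds satisfying $(*)$.

By induction on the level we define, for each interval $I$ of level $j$, a finite partition $\p_I$ of $Y$ such that orbits starting in a common atom stay within $4\eps_j$ of each other during $I$. Let $\Q_I$ be the join of the partitions $\p_{I'}$ over the intervals $I'\subset I$ of level $j-1$; for $j=0$ let $\Q_I$ be trivial. For each atom $Q$ of $\Q_I$ choose a list of points $z\in Z_j$ such that each $y\in Q$ has $\rho_I(y,z)\le\eps_j$ for some $z$ on the list. For $j=0$ the list is $Z_0$, and for $j\ge1$ it can be taken of length at most $e^{\theta2^{-j}L_j}$. The \emph{$I$-label} of $y\in Q$ is the position on the list of the first $z$ with $\rho_I(y,z)\le t_I$. The partition $\p_I$ refines $\Q_I$ according to the labels. It has the required property since $t_I\le2\eps_j$. Note that the labels of $I$ and of its subintervals of lower levels determine the atom of $\p_I$.

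The $a$th symbol of $\chi(y)$ is a pair. Its first entry is the label of $[ap,(a+1)p)$. Its second entry takes one of $k_1$ values and is used as follows. An interval $I$ of level $j\ge1$ corresponds to $L_j/p$ consecutive positions $a$, of which $2^{-j}L_j/p$ satisfy $a\equiv2^{j-1}\pmod{2^j}$. The second entries at these positions can hold $k_1^{2^{-j}L_j/p}\ge e^{\theta2^{-j}L_j}$ values, and we record the $I$-label there. Different levels use different positions. At $a=0$ the second entry is constant. The alphabet has $k=|Z_0|k_1\le e^{(h+3\theta)p}$ symbols.

We check \eqref{seq}, dropping the index $l$. Suppose that $d_n(\chi y,\chi y')\to0$ and fix $j$. On all but a vanishing proportion of the intervals of level $j$ in $[0,pn)$ the two codes agree completely, and so the orbits are $4\eps_j$-close there. Since $j$ is arbitrary, $D_{pn}(y,y')\to0$.

Conversely, suppose that $D_{pn}(y,y')\to0$ and fix $j$. For any $\eta>0$, the orbits are $\eta$-close throughout all but a vanishing proportion of the intervals $I$ of level $j$ in $[0,pn)$. If such an $I$ contains no interval of level at most $j$ that is $\eta$-critical for $y$, then all comparisons with thresholds inside $I$ have the same outcome for $y$ and $y'$. By induction on the level, all labels of level at most $j$ inside $I$ agree. By $(*)$, the proportion of the remaining intervals $I$ is eventually as small as we like, if $\eta$ is small. The labels of levels above $j$ use only positions divisible by $2^j$. Hence $\limsup d_n(\chi y,\chi y')\le2^{-j}$ for every $j$. Theorem \ref{embed} is proved. \qed

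\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{equiv}]
Conditions (a) and (b) are equivalent by Theorem \ref{main}, and (a) implies (c) by Theorem \ref{embed}. The remaining implication is a counting argument in the spirit of \cite{Se}.

Suppose that $\htop(T)=0$. There are $\delta_n\to0$ such that the maximal cardinality $s_n$ of an $(n,\delta_n)$-separated subset of $X$ satisfies $\log s_n=o(n)$. Choose nondecreasing positive integers $r(n)\to\infty$ with $r(n)\log s_n=o(n)$. Cut $\na$ into consecutive intervals, the one starting at $i$ having length $r(i)$. Let $Y_0$ be the set of binary sequences constant on each of these intervals, and let $Y$ be the subshift it generates. For every $r$, each point of $Y$ has only finitely many runs of length at most $r$. So every invariant measure on $Y$ is carried by the two fixed points, and $Y$ has entropy zero.

The intervals meeting $[0,n)$ have lengths at most $r(n)$. By Hoeffding's inequality, a uniformly random element of $Y_0$ is at $d_n$-distance less than $\frac14$ from a given one with probability at most $e^{-n/(8r(n))}$. So $Y_0$ contains at least $e^{n/(8r(n))}$ points at mutual $d_n$-distances at least $\frac14$. A mean embedding would send them, for large $n$, to an $(n,\delta_n)$-separated set with more than $s_n$ points. Thus (c) fails.
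\end{proof}

\begin{proof}[Proof of Corollary \ref{asyn}]
Let $\varphi$ be a continuous mean embedding of $\{0,1\}^\na$ in $(X,T^p)$. Let $\Gamma$ be a Cantor set. List its finite clopen partitions as $\p_1,\p_2,\dots$, each infinitely often, and number the pieces of each. Take $0=N_0<N_1<\dots$ growing rapidly. For $\omega\in\Gamma$ lying in the $r$th piece of $\p_l$ and for $i\in[N_{l-1},N_l)$, let $y(\omega)_i$ be the $r$th binary digit of $i$, counted from the right.

The map $\omega\mapsto y(\omega)$ is continuous. If $\omega,\omega'$ lie in the same piece of $\p_l$, then $d_{N_l}(y(\omega),y(\omega'))\le N_{l-1}/N_l\to0$. Two different binary digits of $i$ disagree with asymptotic frequency $\frac12$. So, if $N_l$ is large enough, this distance is at least $\frac13$ for $\omega,\omega'$ in different pieces. The mean embedding turns these two estimates into the required ones at the times $pN_l$, for large $l$, with $\delta$ depending only on $\varphi$ and $p$. In particular $\varphi\circ y$ is injective, and we take $C=\varphi(y(\Gamma))$.
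\end{proof}

\section{Final remarks}

\begin{rem}\label{local}
The averages over $[0,n)$ in Definition \ref{def} cannot be replaced by averages over all windows $[a,a+n)$, uniformly in $a$. Let $X$ be a uniquely ergodic subshift of entropy $h>0$ and suppose that $\varphi$ embeds the $2$-shift in $(X,T^p)$ in this stronger sense. Fix a small $\eps$ and a large $n$, and let $\mathscr L$ be the set of words of length $pn$ in $X$. For a binary word $v$ of length $n$ let $f_a(v)\in\mathscr L$ be the $a$th $pn$-block of the image of the sequence whose $a$th $n$-block is $v$ and which is zero elsewhere. By the first implication, the $a$th block of $\varphi(y)$ is $\eps$-close to $f_a(v)$ whenever the $a$th block of $y$ is $v$. By the second, $f_a$ takes at least $e^{n/8}$ values.

A sample of $\lceil ne^{-n/8}|\mathscr L|\rceil$ random words of $\mathscr L$ misses the range of $f_a$ with probability at most $e^{-n}$. By Fatou's Lemma, some sample misses it only for a set of indices $a$ of lower density at most $e^{-n}$. Choose the blocks of $y$ so that all other blocks of $\varphi(y)$ are $\eps$-close to the sample. Along a subsequence, $\varphi(y)$ generates an invariant measure whose entropy is at most $h-\frac1{8p}$ plus an error that vanishes as $\eps\to0$ and $n\to\infty$. This contradicts unique ergodicity.
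\end{rem}

\begin{rem}
The assumption on $Y$ in Theorem \ref{embed} cannot be dropped. Let $Y$ consist of disjoint copies $Y_m$ of the $2$-shift shrinking to a fixed point. Its entropy is $\log2$, yet it has no mean embedding in any subshift. Indeed, for large $m$ and $n$ the image of $Y_m$ would lie in a $d_n$-ball of arbitrarily small radius, while containing at least $e^{n/8}$ sequences with distinct prefixes of length $n$.
\end{rem}

\begin{rem}
A mean embedding keeps large mean distances bounded away from zero, but it may shrink them. So it need not preserve chaos DC1, and indeed positive entropy does not imply DC1 \cite{P}.
\end{rem}

\begin{rem}
Theorem \ref{embed} leaves open the case of equal entropies, since our pads take up a small but positive part of the available entropy. We do not know whether the full $2$-shift has a mean embedding in a strictly ergodic model of its own measure of maximal entropy.
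\end{rem}

\begin{thebibliography}{BGKM}

\bibitem[A]{A}
T. Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. IH\'ES {\bf 128}~(2018), 1--119.

\bibitem[BGKM]{BGKM}
F. Blanchard, E. Glasner, S. Kolyada, and A. Maass, \emph{On Li-Yorke pairs}, J. Reine Angew. Math. {\bf 547}~(2002), 51--68.

\bibitem[Bg]{Bg}
D. Burguet, \emph{Embedding asymptotically expansive systems}, Monatsh. Math. {\bf 184}~(2017), 21--49.

\bibitem[Bz]{Bz}
J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. {\bf 100}~(1997), 125--161.

\bibitem[D1]{D1}
T. Downarowicz, \emph{Positive topological entropy implies chaos DC2}, Proc. Amer. Math. Soc. {\bf 142}~(2014), 137--149.

\bibitem[D2]{D2}
T. Downarowicz, {\bf Entropy in dynamical systems}, Cambridge University Press, 2011.

\bibitem[DL]{DL}
T. Downarowicz and Y. Lacroix, \emph{Measure-theoretic chaos}, Ergodic Theory Dynam. Systems {\bf 34}~(2014), 110--131.

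\bibitem[G1]{G1}
P. G\'acs, \emph{Every sequence is reducible to a random one}, Inform. and Control {\bf 70}~(1986), 186--192.

\bibitem[G2]{G2}
P. G\'acs, \emph{Uniform test of algorithmic randomness over a general space}, Theoret. Comput. Sci. {\bf 341}~(2005), 91--137.

\bibitem[GL]{GL}
F. Garc\'ia-Ramos and H. Li, \emph{Local entropy theory and applications}, arXiv:2401.10012 (2026 version).

\bibitem[GW]{GW}
E. Glasner and B. Weiss, \emph{Quasi-factors of zero-entropy systems}, J. Amer. Math. Soc. {\bf 8}~(1995), 665--686.

\bibitem[GJ]{GJ}
M. Gr\"oger and T. J\"ager, \emph{Some remarks on modified power entropy}, Contemp. Math. {\bf 669}~(2016), 105--122.

\bibitem[HK]{HK}
F. Hahn and Y. Katznelson, \emph{On the entropy of uniquely ergodic transformations}, Trans. Amer. Math. Soc. {\bf 126}~(1967), 335--360.

\bibitem[HLY]{HLY}
W. Huang, J. Li, and X. Ye, \emph{Stable sets and mean Li--Yorke chaos in positive entropy systems}, J. Funct. Anal. {\bf 266}~(2014), 3377--3394.

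\bibitem[HL]{HL}
W. Huang and K. Lu, \emph{Entropy, chaos, and weak horseshoe for infinite-dimensional random dynamical systems}, Comm. Pure Appl. Math. {\bf 70}~(2017), 1987--2036.

\bibitem[HY]{HY}
W. Huang and X. Ye, \emph{A local variational relation and applications}, Israel J. Math. {\bf 151}~(2006), 237--279.

\bibitem[K]{K}
A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES {\bf 51}~(1980), 137--173.

\bibitem[KL]{KL}
D. Kerr and H. Li, \emph{Independence in topological and $C^*$-dynamics}, Math. Ann. {\bf 338}~(2007), 869--926.

\bibitem[Ku]{Ku}
A. Ku\v cera, \emph{Measure, $\Pi^0_1$-classes and complete extensions of PA}, Lecture Notes in Math. {\bf 1141}, Springer, 1985, 245--259.

\bibitem[Le]{Le}
L. A. Levin, \emph{Uniform tests of randomness}, Soviet Math. Dokl. {\bf 17}~(1976), 337--340.

\bibitem[LT]{LT}
W. Lin and X. Tian, \emph{Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three}, arXiv:2608.15825.

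\bibitem[Li]{Li}
E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES {\bf 89}~(1999), 227--262.

\bibitem[Mc]{Mc}
C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge University Press, 1989, 148--188.

\bibitem[M1]{M1}
M. Misiurewicz, \emph{Topological conditional entropy}, Studia Math. {\bf 55}~(1976), 175--200.

\bibitem[M2]{M2}
M. Misiurewicz, \emph{Horseshoes for mappings of the interval}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. {\bf 27}~(1979), 167--169.

\bibitem[O]{O}
D. S. Ornstein, {\bf Ergodic theory, randomness, and dynamical systems}, Yale University Press, 1974.

\bibitem[OW]{OW}
D. Ornstein and B. Weiss, \emph{Mean distality and tightness}, Proc. Steklov Inst. Math. {\bf 244}~(2004), 295--302.

\bibitem[P]{P}
R. Pikula, \emph{On some notions of chaos in dimension zero}, Colloq. Math. {\bf 107}~(2007), 167--177.

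\bibitem[SS]{SS}
B. Schweizer and J. Sm\'ital, \emph{Measures of chaos and a spectral decomposition of dynamical systems on the interval}, Trans. Amer. Math. Soc. {\bf 344}~(1994), 737--754.

\bibitem[Se]{Se}
J. Serafin, \emph{Non-existence of a universal zero-entropy system}, Israel J. Math. {\bf 194}~(2013), 349--358.

\bibitem[V]{V}
V. G. Vovk, \emph{On a randomness criterion}, Soviet Math. Dokl. {\bf 35}~(1987), 656--660.

\end{thebibliography}
\end{document}
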